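\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
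\DeclarePairedDelimiter{\set}{\lbrace}{\rbrace}
\DeclarePairedDelimiter{\parens}{\lparen}{\rparen}
\DeclareMathOperator{\meas}{m}
\DeclareMathOperator{\wt}{wt}

\title[The inhomogeneous Duffin--Schaeffer conjecture]{The inhomogeneous Duffin--Schaeffer conjecture: optimal extra divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inhomogeneous Duffin--Schaeffer conjecture predicted that if $\gamma\in\RR$ and $\sum\varphi(q)\psi(q)/q$ diverges, then for almost every $\alpha$ the inequality
\[
\abs*{\alpha-\frac{a+\gamma}{q}}<\frac{\psi(q)}{q}
\]
has infinitely many solutions with $\gcd(a,q)=1$. It was disproved in 2026 by Hauke-Treuer, Maynard and Pollington and by He and Liao. We show that it becomes true, for every $\gamma$ and every $\psi$, if the series still diverges after its terms are divided by $(\log\log q)^{1+\eps}$, and that the exponent $1$ is best possible. For irrational non-Liouville $\gamma$ it is enough to divide by $(\log\log q)^{\eps}$, and this factor cannot be omitted. In both results $\log\log q$ can be replaced by an arithmetic function that is bounded on average. As a byproduct, we obtain a Khintchine theorem for finitely centered moving targets that needs no monotonicity and gives coprime solutions.
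\end{abstract}

\maketitle

\section{Introduction}

Given $\psi:\NN\to\RR_{\geq0}$ and $\gamma\in\RR$, put
\[
E_q(\psi,\gamma)=\set*{\alpha\in[0,1]:\abs{q\alpha-a-\gamma}<\psi(q)\text{ for some }a\in\ZZ\text{ with }\gcd(a,q)=1}
\]
and $W'(\psi,\gamma)=\limsup_{q\to\infty}E_q(\psi,\gamma)$. The Lebesgue measure $\meas(E_q(\psi,\gamma))$ is at most $2\varphi(q)\psi(q)/q$, so $W'(\psi,\gamma)$ is null unless
\begin{equation}\label{eq:DS}
\sum_{q=1}^\infty\frac{\varphi(q)}{q}\psi(q)=\infty.
\end{equation}
For $\gamma=0$ the converse was conjectured by Duffin and Schaeffer~\cite{DS} in 1941.

\begin{theorem*}[Koukoulopoulos--Maynard,~\cite{KM}]
If $\psi:\NN\to\RR_{\geq0}$ satisfies~\eqref{eq:DS}, then $\meas(W'(\psi,0))=1$.
\end{theorem*}

The \emph{inhomogeneous Duffin--Schaeffer conjecture}~\cite{Ramirez} is the same statement with $0$ replaced by an arbitrary $\gamma$. Its weak form, in which the condition $\gcd(a,q)=1$ is dropped from the conclusion, was proved for rational $\gamma$ by Beresnevich, Hauke and Velani~\cite{BHV}, and for all $\gamma$ in the recent preprint~\cite{OpenAI}. The conjecture itself is false. Hauke-Treuer, Maynard and Pollington~\cite{HMP} and He and Liao~\cite{HL} found counterexamples for every nonzero rational $\gamma$ and for certain Liouville numbers. The non-Liouville case is singled out as open in~\cite{HMP}.

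This leaves the question of what should take the place of~\eqref{eq:DS}. We give a sufficient condition for all $\gamma$ (Theorem~\ref{thm:all}) and a weaker one for non-Liouville $\gamma$ (Theorem~\ref{thm:dio}), and we show that the exponents in both are optimal (Theorem~\ref{thm:sharp}).

\subsection{Extra divergence}

Define
\[
\lambda(q)=1+\sum_{p\mid q}\frac{\ln p}{p}.
\]
This function has bounded mean, because $\sum_p p^{-2}\ln p<\infty$, and it satisfies
\begin{equation}\label{eq:lambda}
\frac{q}{\varphi(q)}\ll\lambda(q)\ll\log\log q
\end{equation}
(see Lemma~\ref{lem:lambda}). Our main result is the following.

\begin{theorem}\label{thm:all}
Let $\gamma\in\RR$ and $\psi:\NN\to\RR_{\geq0}$. If for some $\eps>0$
\begin{equation}\label{eq:two}
\sum_{q=1}^\infty\parens*{\frac{\varphi(q)}{q}}^2\frac{\psi(q)}{\lambda(q)^\eps}=\infty,
\end{equation}
then $\meas(W'(\psi,\gamma))=1$.
\end{theorem}

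We call $\gamma$ \emph{non-Liouville} if there is $\tau\geq1$ such that $\norm{d\gamma}\gg d^{-\tau}$ for all $d\in\NN$. Such numbers are irrational. They include all algebraic irrationals, $e$ and $\pi$, and their complement has Hausdorff dimension zero. For them, one factor $\varphi(q)/q$ is enough.

\begin{theorem}\label{thm:dio}
Let $\gamma$ be non-Liouville and $\psi:\NN\to\RR_{\geq0}$. If for some $\eps>0$
\[
\sum_{q=1}^\infty\frac{\varphi(q)}{q}\,\frac{\psi(q)}{\lambda(q)^\eps}=\infty,
\]
then $\meas(W'(\psi,\gamma))=1$.
\end{theorem}

Combining these with~\eqref{eq:lambda} gives the following.

\begin{corollary}\label{cor:loglog}
Suppose that
\[
\sum_{q=1}^\infty\frac{\varphi(q)\psi(q)}{q(\log\log q)^{s}}=\infty.
\]
If $s>1$, then $\meas(W'(\psi,\gamma))=1$ for every $\gamma\in\RR$. If $s>0$, then $\meas(W'(\psi,\gamma))=1$ for every non-Liouville $\gamma$.
\end{corollary}

\begin{remark*}[On notation]
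We write $\norm{x}$ for the distance from $x$ to $\ZZ$, and $\log x$ for $\max\set{1,\ln x}$. The letter $p$ denotes a prime, $\nu_p$ is the $p$-adic valuation, and $\omega(n)$ counts the primes dividing $n$. The symbols $\ll$ and $\asymp$ have their usual meanings, and $x\sim R$ means $R\leq x<2R$.
\end{remark*}

For $\gamma=0$, extra divergence was studied in~\cite{HPV,BHHV,ALMTZ,Aistleitner}, the last of which reached the factor $(\log\log q)^\eps$. There it was a step toward the theorem of Koukoulopoulos and Maynard. For $\gamma\neq0$, Yu~\cite[Theorem~1.8]{Yu} obtained full measure, without coprimality, when $\sum\psi(q)$ still diverges after division by the $(1+\eps)$th power of the divisor function. Michaud and Ram\'irez~\cite{MR} developed Yu's argument to treat decreasing $\psi$ and moving targets, with the factor $(\log q)^{1/2+\eps}$.

\subsection{Optimality}

In the inhomogeneous problem, extra divergence is necessary.

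\begin{theorem}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item[(a)] There is a residual set $\calG\subset\RR$, containing every nonzero rational, such that for each $\gamma\in\calG$ there is $\psi$ with $\meas(W'(\psi,\gamma))=0$ and
\[
\sum_{q=1}^\infty\frac{\psi(q)}{(\log\log q)^{2-\eps}}=\infty\qquad\text{for every }\eps>0.
\]
\item[(b)] For every $\gamma\neq0$ there is $\psi$ with $\meas(W'(\psi,\gamma))=0$ and
\[
\sum_{q=1}^\infty\parens*{\frac{\varphi(q)}{q}}^{2-\eps}\psi(q)=\infty\qquad\text{for every }\eps>0.
\]
\end{enumerate}
\end{theorem}

By~(a) and~\eqref{eq:lambda}, the exponent $2$ in Theorem~\ref{thm:all} cannot be lowered, and the first assertion of Corollary~\ref{cor:loglog} is false for every $s<1$. By~(b), the second assertion is false at $s=0$ for every non-Liouville $\gamma$. So the critical value of $s$ is exactly $1$ for $\gamma\in\calG$, and exactly $0$ for non-Liouville $\gamma$.

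\subsection{Finitely centered targets}

Since Theorem~\ref{thm:all} places no restriction on the support of $\psi$, it allows the inhomogeneous parameter to move within a finite set.

\begin{corollary}\label{cor:finite}
Let $\NN=\pi_1\cup\dots\cup\pi_\ell$ and $\sigma_1,\dots,\sigma_\ell\in\RR$. If $\psi$ satisfies~\eqref{eq:two}, then $\meas(W'(\bone_{\pi_k}\psi,\sigma_k))=1$ for some $k$.
\end{corollary}

\begin{proof}
The series~\eqref{eq:two} diverges over one of the sets $\pi_k$.
\end{proof}

The function $\lambda$ is bounded on a set of positive lower density. By~\eqref{eq:lambda} and partial summation, every decreasing $\psi$ with $\sum\psi(q)=\infty$ therefore satisfies~\eqref{eq:two}. Thus Corollary~\ref{cor:finite} contains the theorem on finitely centered targets in~\cite[Theorem~3]{MR}. We do not treat general moving targets here.

\subsection{Other remarks}

Theorems~\ref{thm:all} and~\ref{thm:dio} are proved together by a second moment argument, which has two difficulties that are absent when $\gamma=0$.

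First, the points $(a+\gamma)/q$ and $(b+\gamma)/r$ may be far closer than $1/\operatorname{lcm}(q,r)$. If $r/q=u/v$ in lowest terms, this happens when $\norm{(u-v)\gamma}$ is small. We show that such pairs are rare unless they come from a very good rational approximation $A/B$ to $\gamma$. In that case we remove them by Schmidt's shifted reduction $\gcd(aB+A,q)=1$ (see~\cite{Schmidt} and~\cite[\S5]{MR}). Imposing it on top of $\gcd(a,q)=1$ accounts for the second factor $\varphi(q)/q$. A dichotomy between rotation estimates and rational approximations also appears in~\cite{OpenAI}, but we use no result of that paper.

Second, the residue classes forbidden to $a$ and to $b$ may line up modulo many primes, which inflates the overlap. We show that this too is rare.

Both steps use two counting tools. Proposition~\ref{prop:structure} adapts the method of Koukoulopoulos and Maynard~\cite{KM}, in the form given by Green and Walker~\cite{GW} and by Hauke, Vazquez Saez and Walker~\cite{HVW}. It is effective when $u$ is large. When $u$ is small we use Proposition~\ref{prop:ratios}, which says that a sparse set of ratios $r/q$ cannot carry many pairs.

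We do not know whether Theorem~\ref{thm:all} holds with $\eps=0$. By Theorem~\ref{thm:sharp}(b), the exponent $2$ in such a statement would be optimal for every $\gamma\neq0$.

\section{Measure theoretic statements}

We need no zero-one law. The following lemma gives full measure directly. It is a version for functions of a principle of Beresnevich, Hauke and Velani~\cite[Theorem~5]{BHV}: quasi-independence on average (QIA) and equidistribution together imply full measure.

\begin{lemma}\label{lem:full}
Let $E_q\subset[0,1]$ be measurable. Suppose that $(F_i)$ is a bounded sequence in $L^2[0,1]$, that $F_i$ vanishes outside $\bigcup_{q\geq i}E_q$, that $\int F_i=1$, and that $\widehat{F_i}(n)\to0$ for each integer $n\neq0$. Then $\meas(\limsup E_q)=1$.
\end{lemma}

\begin{proof}
Trigonometric polynomials are dense in $L^2$, so $F_i\to1$ weakly. If $Z$ is the complement of $\bigcup_{q\geq Q}E_q$, then $\meas(Z)=\lim_i\int_ZF_i=0$. This holds for every $Q$.
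\end{proof}

\section{Number theoretic statements}

\begin{lemma}\label{lem:lambda}
The bounds~\eqref{eq:lambda} hold, and $\sum_{d\mid q}(\ln d)/d\ll\lambda(q)^2$.
\end{lemma}

\begin{proof}
We use Mertens' estimates. Splitting the primes at $e^{\lambda(q)}$ gives $\sum_{p\mid q}1/p\leq\ln\lambda(q)+O(1)$, hence $q/\varphi(q)\ll\lambda(q)$. Splitting them at $\log q$ gives $\lambda(q)\ll\log\log q$. Finally,
\[
\sum_{d\mid q}\frac{\ln d}{d}\leq\sum_{p^k\mid q}\frac{\ln p}{p^k}\sum_{d\mid q}\frac1d\ll\lambda(q)\frac{q}{\varphi(q)}.\qedhere
\]
\end{proof}

\subsection{Rotations}

The next two lemmas are standard statements of Vinogradov type.

\begin{lemma}\label{lem:linear}
Let $\beta\in\RR$, $N\geq1$, $0<\xi\leq1$ and $0<\rho\leq\xi/25$. If $\norm{n\beta}\leq\rho$ for at least $\xi N$ integers $1\leq n\leq N$, then there is an integer $1\leq d\leq1/\xi$ with $\norm{d\beta}\leq\rho/(\xi N)$.
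\end{lemma}

\begin{proof}
The parallelogram $\set{(x,y):\abs{x}\leq N,\ \abs{x\beta-y}\leq\rho}$ has area $4\rho N$. If its lattice points were not collinear, they would be the vertices of a triangulation of their convex hull by triangles of area $1/2$, so there would be at most $24\rho N<\xi N$ of them. Hence they are multiples of one primitive vector $(d,e)$ with $d\geq1$, and the parallelogram contains $t(d,e)$ for some $t\geq\xi N$.
\end{proof}

\begin{lemma}\label{lem:bilinear}
Let $\beta,\beta'\in\RR$, $0<\xi\leq1$ and $0<\rho\leq\xi^2/800$. Let $R,S\in\NN$ satisfy $RS\geq16/\xi^2$. If $\norm{\beta xy-\beta'}\leq\rho$ for at least $\xi RS$ pairs of integers $x\sim R$, $y\sim S$, then there is an integer $d\geq1$ with
\[
d\ll\xi^{-3}\qquad\text{and}\qquad\norm{d\beta}\ll\frac{\rho}{\xi^3RS}.
\]
\end{lemma}

\begin{proof}
We may assume $R\geq S$, so that $\xi R\geq4$. At least $\xi S/2$ values of $y$ occur with at least $\xi R/2$ values of $x$. For such $y$, subtracting the least $x$ from the others gives at least $\xi R/4$ integers $1\leq n\leq R$ with $\norm{n\beta y}\leq2\rho$. Lemma~\ref{lem:linear} gives $d_y\leq4/\xi$ with
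\[
\norm{d_y\beta y}\leq8\rho/(\xi R)\leq2\rho.
\]
Some value $d'$ of $d_y$ is shared by at least $\xi^2S/8$ values of $y$. Apply Lemma~\ref{lem:linear} again, to $d'\beta$, with $N=2S$, density $\xi^2/16$ and width $8\rho/(\xi R)$.
\end{proof}

\subsection{Counting pairs of denominators}

In this subsection $\Lambda\geq2$, $0<\theta\leq1$ and $M>0$ are parameters with $1/\theta\ll\Lambda$ and $M\leq\Lambda^3$. Let $\psi_1,\psi_2:\NN\to\RR_{\geq0}$ each have sum at most $M$, and be supported on finitely many integers $n$, all satisfying
\begin{equation}\label{eq:support}
\lambda(n)\leq\Lambda\qquad\text{and}\qquad\varphi(n)/n\geq\theta.
\end{equation}
Note that~\eqref{eq:support} passes from $n$ to its divisors.

A \emph{pair} is an element $(q,r)\in\NN^2$ with $\psi_1(q)\psi_2(r)>0$. For a pair we always write
\[
g=\gcd(q,r),\qquad q=gv,\qquad r=gu.
\]
A set $\calE$ of pairs has \emph{type} $(\Delta_1,\Delta_2)$ if $u\psi_1(q)\sim\Delta_1$ and $v\psi_2(r)\sim\Delta_2$ throughout $\calE$. Its \emph{weight} is
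\[
\wt(\calE)=\sum_{(q,r)\in\calE}\psi_1(q)\psi_2(r).
\]

\begin{proposition}[Few ratios]\label{prop:ratios}
Let $\calE$ have type $(\Delta_1,\Delta_2)$. Suppose that $u\sim U$ and $v\sim V$ throughout $\calE$, and that $(u,v)$ takes at most $\xi UV$ values. If $M,U,V,1/\Delta_1,1/\Delta_2\leq Y$, then for every $\delta>0$
\[
\wt(\calE)\ll_\delta Y^\delta M\sqrt{\xi\Delta_1\Delta_2}.
\]
\end{proposition}

\begin{proof}
Let $0<\delta<1$ and $s=2/(1+\delta)$. We claim that for finitely supported $F,G:\NN\to\RR_{\geq0}$,
\begin{equation}\label{eq:L2}
\sum_{\gcd(u,v)=1}\frac{1}{(uv)^\delta}\parens*{\sum_gF(gv)G(gu)}^2\ll_\delta\norm{F}_{\ell^s}^2\norm{G}_{\ell^s}^2.
\end{equation}

First consider a single prime. Let $x,y$ be nonnegative, finitely supported sequences on $\ZZ$ with $\ell^s$ norm $1$, and put $c_j=\sum_ix_iy_{i+j}$. Since $s<2$, we have $c_j\leq1$. Choose $k$ to maximize $x_ky_k$. Then
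\[
c_0\leq(x_ky_k)^{1-s/2}\sum_i(x_iy_i)^{s/2}\leq(x_ky_k)^{1-s/2},
\]
so both $1-x_k^s$ and $1-y_k^s$ are $O_\delta(1-c_0)$. For $j\neq0$, separating the term $i=k$ and applying Cauchy--Schwarz to the rest gives
\[
c_j\leq(1-y_k^s)^{1/s}+(1-x_k^s)^{1/s}\ll_\delta(1-c_0)^{1/2}.
\]
Therefore $\sum_jp^{-\delta\abs{j}}c_j^2\leq c_0+O_\delta(p^{-\delta})(1-c_0)$. By homogeneity,
\begin{equation}\label{eq:oneprime}
\sum_jp^{-\delta\abs{j}}\parens*{\sum_ix_iy_{i+j}}^2\leq K_p\norm{x}_{\ell^s}^2\norm{y}_{\ell^s}^2,
\end{equation}
where $1\leq K_p\ll_\delta1$, and $K_p=1$ once $p$ is large in terms of $\delta$.

Now~\eqref{eq:L2} follows, with constant $\prod_pK_p$, by induction on the set of primes that divide elements of the supports. Indeed, for $p\nmid n$ put $F_i(n)=F(p^in)$ and $G_i(n)=G(p^in)$. By Minkowski's inequality and the inductive hypothesis, the terms of~\eqref{eq:L2} with $\nu_p(u/v)=j$ sum to at most the inductive constant times $p^{-\delta\abs{j}}\parens{\sum_i\norm{F_i}_{\ell^s}\norm{G_{i+j}}_{\ell^s}}^2$. Summing over $j$ with~\eqref{eq:oneprime} completes the induction.

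Let $F$ and $G$ be the indicator functions of the two projections of $\calE$. These have at most $2MU/\Delta_1$ and $2MV/\Delta_2$ elements. By Cauchy--Schwarz and~\eqref{eq:L2},
\[
\#\calE\ll_\delta(\xi UV)^{1/2}(UV)^{\delta/2}\parens*{\frac{M^2UV}{\Delta_1\Delta_2}}^{(1+\delta)/2}.
\]
Each pair has weight at most $4\Delta_1\Delta_2/(UV)$. The proposition follows after renaming $\delta$.
\end{proof}

The proof of the next proposition follows~\cite{KM,GW,HVW}. We need a form that applies to an arbitrary set of pairs and that gains a power of $u_0v_0$.

\begin{proposition}[Structure]\label{prop:structure}
Let $0<\delta\leq1/100$, and let $\calE\neq\emptyset$ have type $(\Delta_1,\Delta_2)$. There are a nonempty $\calF\subset\calE$, positive integers $N_1,N_2,u_0,v_0$, and powers of two $U_1,U_2$ with the following properties. For $(q,r)\in\calF$, write $q/N_1=u_1/v_1$ and $r/N_2=u_2/v_2$ in lowest terms. Then
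\begin{equation}\label{eq:shape}
u=u_0u_2v_1,\qquad v=v_0u_1v_2,\qquad u_1\sim U_1,\qquad u_2\sim U_2.
\end{equation}
Moreover,
\begin{equation}\label{eq:structure}
\wt(\calE)\ll_\delta\frac{M^{1+2\delta}(\Delta_1\Delta_2\Sigma)^{1/2-\delta}}{(u_0v_0)^{\delta/2}},\qquad\text{where}\quad\Sigma=\sum_{\calF}\frac{1}{u_1v_1u_2v_2}.
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof depend on $\delta$. Put $\sigma=1/2+\delta$ and $\mu=1/2-3\delta/2$. We repeatedly use the inequality $\sum_i(a_ib_i)^\sigma\leq(\sum_ia_i)^\sigma(\sum_ib_i)^\sigma$ for nonnegative sequences.

For nonempty $\calF\subset\calE$, let $M_1(\calF)$ and $M_2(\calF)$ be the sums of $\psi_1$ and $\psi_2$ over the two projections of $\calF$. Let $\calP(\calF)$ be the set of primes for which $(\nu_p(q),\nu_p(r))$ is constant on $\calF$. Define
\[
R(\calF)=\frac{\wt(\calF)}{(M_1(\calF)M_2(\calF))^\sigma},\qquad Q(\calF)=R(\calF)\prod_{p\in\calP(\calF)}p^{\mu\abs{\nu_p(q)-\nu_p(r)}}.
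\]
Fix $p\notin\calP(\calF)$. Let $\calF_{ij}$ be the part of $\calF$ on which $\nu_p(q)=i$ and $\nu_p(r)=j$, and put $m_{ij}=\wt(\calF_{ij})/\wt(\calF)$. Let $a_i$ be the proportion of $M_1(\calF)$ coming from $\nu_p(q)=i$, and define $b_j$ likewise. When $\calF_{ij}\neq\emptyset$,
\[
Q(\calF_{ij})\geq Q(\calF)\,\frac{m_{ij}}{(a_ib_j)^\sigma p^{-\mu\abs{i-j}}}.
\]
The numerators on the right sum to $1$ and the denominators sum to $O(1)$. So we can make the valuations at any one prime constant while losing only a constant factor in $Q$. Do this for all $p\leq p_0$, where $p_0=p_0(\delta)$ is large, and then pass to a subset $\calF'$ that maximizes $Q$. We have $Q(\calF')\gg\wt(\calE)M^{-2\sigma}$. Put $\calP=\calP(\calF')$. Every $p\notin\calP$ exceeds $p_0$ and, by maximality, the quantities attached to $\calF'$ satisfy
\begin{equation}\label{eq:mij}
m_{ij}\leq(a_ib_j)^\sigma p^{-\mu\abs{i-j}}.
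\end{equation}

For such $p$, choose $k=k_p$ to maximize $a_kb_k$, and write $a_kb_k=1-\beta$. Then $a_k,b_k\geq1-\beta$. By~\eqref{eq:mij},
\[
\sum_im_{ii}\leq(1-\beta)^\delta\leq1-\delta\beta,\qquad\sum_im_{i,i+d}\leq2\beta^\sigma p^{-\mu\abs{d}}\quad(d\neq0).
\]
As the $m_{ij}$ sum to $1$, we get $\beta\ll p^{-\mu}\beta^\sigma$, that is, $\beta\ll p^{-\mu/(1-\sigma)}$. If $\abs{i-k}+\abs{j-k}\geq2$, then either $i,j\neq k$ or $\abs{i-j}\geq2$. Hence
\[
\sum_{\abs{i-k}+\abs{j-k}\geq2}m_{ij}\ll\beta^{2\sigma}+p^{-2\mu}\beta^\sigma\ll p^{-1-\delta/2},
\]
because $2\sigma\mu/(1-\sigma)=(1+2\delta)(1-3\delta)/(1-2\delta)\geq1+\delta/2$. Delete these pairs for every $p\notin\calP$. If $p_0$ is large, at most half the weight is lost, so $R$ falls by a factor of at most $2$.

Let $N_1$ and $N_2$ have the valuations of $q$ and $r$, respectively, at primes in $\calP$, and valuation $k_p$ at the finitely many other primes. Let $u_0$ and $v_0$ be the parts of $u$ and $v$ composed of primes in $\calP$. For a surviving pair, the integers $u_1,v_1,u_2,v_2$ are pairwise coprime and have no prime factor in $\calP$. This gives the two identities in~\eqref{eq:shape}.

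Split the surviving pairs into classes according to the dyadic ranges of $u_1$ and $u_2$. A given $q$ determines $u_1$ and $v_1$, and confines $u_2$ to two dyadic ranges because $u_0u_2v_1\psi_1(q)\sim\Delta_1$. So each $q$ occurs in at most two classes, and the same holds for each $r$. Therefore some class $\calF$ has $R(\calF)\gg R(\calF')$. Since $\wt(\calF)\leq M_1(\calF)M_2(\calF)$, we conclude that
\[
\wt(\calE)M^{-2\sigma}\ll R(\calF)(u_0v_0)^\mu\leq\wt(\calF)^{1-\sigma}(u_0v_0)^\mu.
\]
Finally $\wt(\calF)\leq4\Delta_1\Delta_2\Sigma/(u_0v_0)$, and~\eqref{eq:structure} follows.
\end{proof}

A \emph{box} is a set of quadruples $u_i\sim U_i$, $v_i\sim V_i$ $(i=1,2)$, where $V_1,V_2\geq1$ are powers of two. We call $\calF$ \emph{$\xi$-thin} if its quadruples fill at most a proportion $\xi$ of every box. Every $\calF$ is $1$-thin.

\begin{corollary}\label{cor:count}
If $\calE$ has type $(\Delta_1,\Delta_2)$ and $0<\delta\leq1/100$, then
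\begin{equation}\label{eq:sharpcount}
\wt(\calE)\ll_\delta\theta^{-1}M^{1+2\delta}(\Delta_1\Delta_2)^{1/2-\delta}.
\end{equation}
If Proposition~\ref{prop:structure} is applied with $\delta=\delta_0:=10^{-4}$, and $\calF$ is $\xi$-thin with $0<\xi\leq1$, then
\begin{equation}\label{eq:thincount}
\wt(\calE)\ll\Lambda^5(\Delta_1\Delta_2)^{1/2-\delta_0}\,\xi^{1/7}(u_0v_0)^{-\delta_0/2}.
\end{equation}
\end{corollary}

\begin{proof}
If $v_1$ occurs in $\calF$, then $N_1/v_1$ is an integer dividing $q$, so it satisfies~\eqref{eq:support}. Summing over the values that occur,
\[
\sum_{v_1}\frac1{v_1}\leq\frac{1}{\theta N_1}\sum_{v_1\mid N_1}\varphi(N_1/v_1)=\frac1\theta.
\]
The same holds for $v_2$. Thus $\Sigma\leq\theta^{-2}$, which gives~\eqref{eq:sharpcount}.

For~\eqref{eq:thincount}, let $T=\lceil\xi^{-1/3}\rceil$. Pairs with $v_1,v_2<2^T$ contribute at most $\xi T^2$ to $\Sigma$. For fixed $r$, that is, for fixed $(u_2,v_2)$, we have $v_1\mid r$. By Lemma~\ref{lem:lambda}, the sum of $1/v_1$ over $v_1\geq2^T$ is then $O(\Lambda^2/T)$. So pairs with $v_1\geq2^T$ contribute $O(\theta^{-1}\Lambda^2/T)$, and so do pairs with $v_2\geq2^T$. Hence $\Sigma\ll\Lambda^3\xi^{1/3}$. Insert this into~\eqref{eq:structure}.
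\end{proof}

\section{Overlap estimates}

In this section and the next, $\gamma$ is fixed. We put $\kappa=2$ for Theorem~\ref{thm:all}. We put $\kappa=1$ for Theorem~\ref{thm:dio}, in which case $\norm{d\gamma}\gg d^{-\tau}$. Fix $0<\eta<1/10$. Implied constants may depend on $\gamma$, $\tau$ and $\eta$.

A \emph{block} consists of a finite set $\calQ\subset\NN$, a function $\psi$ with support $\calQ$ whose nonzero values lie in $\set{2^i:i\in\ZZ}$, and parameters $\Lambda,\theta$. We require that $1/\theta\ll\Lambda$, that~\eqref{eq:support} holds on $\calQ$, and that
\begin{equation}\label{eq:mass}
M:=\sum_{q\in\calQ}\psi(q)\asymp\theta^{-\kappa}\Lambda^\eta.
\end{equation}
We always take $\Lambda\geq\Lambda_0$, where $\Lambda_0$ is sufficiently large in terms of $\gamma,\tau,\eta$. In particular $M\leq\Lambda^3$, and the previous section applies with $\psi_1=\psi_2=\psi$.

Fix a block. By Dirichlet's theorem, for $q\in\calQ$ we can choose coprime integers $A_q,B_q$, \emph{depending only on the value $\psi(q)$}, such that
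\begin{equation}\label{eq:dirichlet}
1\leq B_q\leq\max\set{1,\psi(q)^{-1/2}},\qquad\abs{B_q\gamma-A_q}\leq\min\set{1,\psi(q)^{1/2}}.
\end{equation}
Define sets of forbidden residues $\Omega_q(p)\subset\ZZ/p\ZZ$ by
\[
\Omega_q(p)=\begin{cases}
\emptyset&\text{if }p\nmid q,\\
\set{0}\cup\set{a:aB_q+A_q\equiv0}&\text{if }p\mid q,\ p\neq2\text{ and }\kappa=2,\\
\set{0}&\text{otherwise.}
\end{cases}
\]
Each has at most $\kappa$ elements and is a proper subset. Let $S_q$ be the set of integers that avoid $\Omega_q(p)$ for all $p$, let $s_q>0$ be its density, and put
\[
f_q(\alpha)=\frac1{s_q}\,\#\set{a\in S_q:\abs{q\alpha-a-\gamma}<\psi(q)}.
\]
Then $f_q$ has period $1$, vanishes on $[0,1]\setminus E_q(\psi,\gamma)$, and satisfies $\int_0^1f_q=2\psi(q)$.

\begin{lemma}\label{lem:equi}
For each integer $n\neq0$, we have $\widehat{f_q}(n)/\psi(q)\to0$ as $q\to\infty$, uniformly over blocks containing $q$.
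\end{lemma}

\begin{proof}
The quantity $\abs{\widehat{f_q}(n)}/(2\psi(q))$ is at most the modulus of the mean of $e^{2\pi ina/q}$ over $a\in S_q$ modulo $q$. This mean factors over the prime powers exactly dividing $q$, and each factor has modulus at most $1$. Let $p^k$ be the largest of these prime powers; it tends to infinity with $q$. If $p^{k-1}\nmid n$, its factor vanishes. Otherwise $p\geq p^k/\abs{n}$ is large, and as $p^k\nmid n$, the factor has modulus at most $2/(p-2)$.
\end{proof}

For a pair $(q,r)$, put
\[
D=\max\set{u\psi(q),v\psi(r)},\qquad J=\set{j\in\ZZ:\abs{j+(u-v)\gamma}<2D}.
\]
Let $\calC$ be the set of primes dividing $g$ but not $uv$. For $p\in\calC$ put
\[
c_p(j)=\#\set{(a,b)\in\Omega_q(p)\times\Omega_r(p):ua-vb\equiv j\ (\mathrm{mod}\ p)}.
\]
Then $c_p(j)\leq\kappa$ and $\sum_{j\bmod p}c_p(j)\leq4$.

\begin{lemma}[Overlap estimates]\label{lem:overlap}
Let $q,r\in\calQ$.
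\begin{enumerate}
\item[(i)] If $\int_0^1f_qf_r>0$, then $ua-vb\in J$ for some $a\in S_q$ and $b\in S_r$.
\item[(ii)] We have $\int_0^1f_qf_r\ll\Lambda^4\psi(q)\psi(r)(1+1/D)$. If $uv$ is a power of two, then $\Lambda^4$ can be replaced by $\theta^{-\kappa}$.
\item[(iii)] Let $C\geq1$, $X\geq\max\set{\Lambda,D/2}$, $y=(\eta/10)\ln X$ and $z=X^{4C}$. If
\begin{equation}\label{eq:regular}
\sum_{p\mid uv,\ p>y}\frac1p\leq\frac{55C}{\eta},
\end{equation}
then
\[
\int_0^1f_qf_r\ll_C\psi(q)\psi(r)\parens*{1+\frac{X^{\eta/6}G}{D}},
\]
where $G$ is the largest of $1$ and the numbers $G(j)=\prod_{p\in\calC,\,p>z}(1+c_p(j)/p)$, $j\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\frac{a+\gamma}{q}-\frac{b+\gamma}{r}=\frac{ua-vb+(u-v)\gamma}{guv}.
\]
So the intervals attached to $a$ and $b$ can meet only if $ua-vb\in J$, which proves~(i). Their intersection has length at most $2\psi(q)\psi(r)/(gD)$.

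For each $j$, the solutions of $ua-vb=j$, up to translation by multiples of the vector $(q,r)$, are $(a_0+vt,b_0+ut)$ with $t$ running modulo $g$. For $(a,b)$ uniformly distributed in $(\ZZ/p\ZZ)^2$, define
\[
h_p(j)=\frac{\mathbb{P}\parens*{a\notin\Omega_q(p),\ b\notin\Omega_r(p)\mid ua-vb\equiv j}}{\mathbb{P}(a\notin\Omega_q(p))\,\mathbb{P}(b\notin\Omega_r(p))}.
\]
The Chinese remainder theorem gives
\begin{equation}\label{eq:overlap}
\int_0^1f_qf_r\leq\frac{2\psi(q)\psi(r)}{D}\sum_{j\in J}\prod_ph_p(j).
\end{equation}
Each $h_p$ has mean $1$ modulo $p$, and $h_p=1$ unless $p\in\calC$ or $p\mid uv$. Given $j$, at least one of $a,b$ is still uniform, since $\gcd(u,v)=1$. Hence always
\[
h_p(j)\leq1+2/p+O(p^{-2}).
\]
For $p\in\calC$ both are uniform, and inclusion--exclusion gives
\[
h_p(j)=1+c_p(j)/p+O(p^{-2}).
\]
Since $\#J\leq4D+1$ and $\prod_{p\mid n}(1+1/p)\leq1/\theta$ for $n\in\calQ$, part~(ii) follows.

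For~(iii), let $H(j)=\prod_{p\leq y}h_p(j)$. This function has mean $1$ and period $P=\prod_{p\leq y}p\leq4^y\leq X^{\eta/7}$. By~\eqref{eq:regular},
\[
\prod_ph_p(j)\ll_CH^*(j)G(j),\qquad\text{where}\quad H^*(j)=H(j)\prod_{p\in\calC,\ y<p\leq z}\parens*{1+\frac{c_p(j)}{p}}.
\]
Expand the last product as a sum over squarefree $d$, all of which are coprime to $P$. The sum of $H$ over the elements of $J$ in one class modulo $d$ is at most $\#J/d+1+P$. Therefore
\[
\sum_{j\in J}H^*(j)\leq\sum_d\frac{4^{\omega(d)}}{d}\parens*{\frac{\#J}{d}+1+P}\ll D+P(\ln z)^4\ll_CD+X^{\eta/6}.
\]
This accounts for the $j$ with $G(j)\leq e$. As $J$ consists of at most $z$ consecutive integers,
\[
\sum_{j\in J}\ln G(j)\leq4\sum_{p\mid q}\frac1p\ll\ln\Lambda.
\]
So there are $O(\ln\Lambda)$ other values of $j$. Each contributes $O((\ln z)^2G)$, because $H^*(j)\ll(\ln z)^2$. Inserting these bounds into~\eqref{eq:overlap} proves~(iii).
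\end{proof}

\section{QIA on a block}

The purpose of this section is to prove the following proposition and deduce Theorems~\ref{thm:all} and~\ref{thm:dio}.

\begin{proposition}\label{prop:qia}
For every block, $\sum_{q,r\in\calQ}\int_0^1f_qf_r\ll M^2$.
\end{proposition}

By symmetry we consider only pairs with $u\geq v$. We sort them by type $(\Delta_1,\Delta_2)$, with $\Delta_1,\Delta_2\in\set{2^i:i\in\ZZ}$, and put $\Delta=\max\set{\Delta_1,\Delta_2}$. Thus $D\sim\Delta$. The \emph{contribution} of a set of pairs is the sum of $\int_0^1f_qf_r$ over it. Proposition~\ref{prop:qia} is the combination of Lemmas~\ref{lem:small} and~\ref{lem:large}.

\subsection{Near coincidences}

\begin{lemma}\label{lem:small}
There is a constant $K\geq3$ such that the pairs with $\Delta<\Lambda^{-K}$ contribute $O(M^2)$.
\end{lemma}

\begin{proof}
If $uv$ is a power of two, then $r=2^iq$ with $i\geq0$, and $D\geq(2^i\psi(q)\psi(r))^{1/2}$. By Lemma~\ref{lem:overlap}(ii), Cauchy--Schwarz and~\eqref{eq:mass}, these pairs contribute
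\[
\ll\theta^{-\kappa}\sum_{i\geq0}2^{-i/2}\sum_q\sqrt{\psi(q)\psi(2^iq)}\ll\theta^{-\kappa}M\ll M^2.
\]
Discard them, together with the pairs for which $\int_0^1f_qf_r=0$.

Fix $\Delta<\Lambda^{-3}$ and put $X=1/\Delta$. Every remaining pair with this $\Delta$ has $u>v$, and has $a\in S_q$ and $b\in S_r$ such that
\begin{equation}\label{eq:close}
\abs{ua-vb+(u-v)\gamma}<4/X.
\end{equation}
Call a set of such pairs \emph{negligible} if its weight is $O(\Lambda^5\Delta X^{-c})$, for some $c>0$ that is absolute when $\kappa=2$ and depends only on $\tau$ when $\kappa=1$. We will show that the whole set is negligible. By Lemma~\ref{lem:overlap}(ii) it then contributes $O(\Lambda^9X^{-c})$. The sum of this over powers of two $X>\Lambda^K$ is $O(1)$ if $K$ is large, which will prove the lemma.

By~\eqref{eq:thincount} with $\xi=1$ and a geometric sum, the types with $\min\set{\Delta_1,\Delta_2}<X^{-11/10}$ are together negligible. There are $O(\ln X)$ other types, so we may fix one. Then
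\begin{equation}\label{eq:balanced}
X^{-11/10}/u\leq\psi(q),\psi(r)\leq2/X.
\end{equation}
Call a pair \emph{resonant} if there is a reduced fraction $A/B$ with
\begin{equation}\label{eq:resonant}
1\leq B\leq X^{1/4}\qquad\text{and}\qquad\abs{\gamma-A/B}\leq X^{-9/10}/u.
\end{equation}

\subsubsection*{Case 1: resonant pairs}
Distinct fractions with denominators at most $X^{1/4}$ differ by at least $X^{-1/2}$, so $A/B$ is the same for all these pairs. By~\eqref{eq:close} and~\eqref{eq:resonant}, the integer $B(ua-vb)+A(u-v)$ has modulus at most $4X^{-3/4}+X^{-13/20}<1$. It therefore vanishes, so
\begin{equation}\label{eq:exact}
u(aB+A)=v(bB+A)\qquad\text{and}\qquad B\mid u-v.
\end{equation}

Suppose $\kappa=2$. By~\eqref{eq:dirichlet} and~\eqref{eq:balanced},
\[
\abs{AB_q-A_qB}\leq BB_q\abs{\gamma-A/B}+B\abs{B_q\gamma-A_q}\leq X^{-1/10}+2X^{-1/4}<1.
\]
Hence $(A_q,B_q)=(A,B)$, and likewise $(A_r,B_r)=(A,B)$. Now~\eqref{eq:exact} shows that $v$ divides both $q$ and $aB_q+A_q$. As $a\in S_q$, the integer $v$ has no odd prime factor. The same goes for $u$. But such pairs were discarded, so this case is empty.

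Suppose $\kappa=1$. Then $B^{-\tau}\ll\norm{B\gamma}\leq X^{-13/20}/u$, so $B\gg X^{1/(2\tau)}$ and $u\ll X^\tau$. In a dyadic range $u\sim U$, $v\sim V$, the difference $u-v$ is a positive multiple of $B$ less than $2U$, so $(u,v)$ takes at most $2UV/B$ values. There are $O((\ln X)^2)$ ranges. By Proposition~\ref{prop:ratios}, these pairs are negligible.

\subsubsection*{Case 2: nonresonant pairs with $u\leq X^{30}$}
Fix a dyadic range $u\sim U$, $v\sim V$ that contains such a pair. Suppose that at least $2UX^{-1/20}$ integers $1\leq n\leq2U$ satisfy $\norm{n\gamma}\leq4/X$. Then Lemma~\ref{lem:linear} gives $d\leq X^{1/20}$ with $\norm{d\gamma}\leq4X^{-19/20}/u$, and the pair is resonant. So there are fewer such $n$. By~\eqref{eq:close}, $(u,v)$ takes at most $2X^{-1/20}UV$ values. Again Proposition~\ref{prop:ratios} shows that these pairs are negligible.

\subsubsection*{Case 3: nonresonant pairs with $u>X^{30}$}
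There is at most one reduced fraction $A/B$ with
\begin{equation}\label{eq:unique}
1\leq B\leq X^{11}\qquad\text{and}\qquad\abs{\gamma-A/B}\leq X^{-30}.
\end{equation}
If it exists, we first remove the pairs with $\gcd(u,B)\geq X^{1/5}$. To see that they are negligible, fix $e\mid B$ with $e\geq X^{1/5}$, and map each pair with $e\mid u$ to $(q,r/e)$. With respect to $\psi_1=\psi$ and $\psi_2(n)=\psi(en)$, the image has the same weight and has type $(\Delta_1/e,\Delta_2)$. By~\eqref{eq:thincount}, this weight is $O(\Lambda^5\Delta X^{-1/20})$. There are $O(X^{1/100})$ choices of $e$, by the divisor bound.

Apply Proposition~\ref{prop:structure} with $\delta=\delta_0$ to the set $\calE$ of pairs that remain. If $\calF$ is $\xi$-thin, then~\eqref{eq:thincount} gives
\[
\wt(\calE)\ll\Lambda^5\Delta X^{2\delta_0}\xi^{1/7}(u_0v_0)^{-\delta_0/2}.
\]
So $\calE$ is negligible if $u_0v_0>X^{10}$, or if $\calF$ is $X^{-1/100}$-thin. Suppose neither holds. Then in some box we can fix $u_1$ and $v_2$, and hence $v$, so that at least $X^{-1/100}U_2V_1$ choices of $(u_2,v_1)$ give pairs in $\calF$. By~\eqref{eq:shape} and~\eqref{eq:close}, they satisfy
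\[
\norm{(u_0\gamma)u_2v_1-v\gamma}\leq4/X.
\]
For these pairs $u\asymp u_0U_2V_1$, so $U_2V_1\gg X^{20}$. Lemma~\ref{lem:bilinear} gives $d\ll X^{3/100}$ with $\norm{du_0\gamma}\ll X^{-97/100}/(U_2V_1)$. Thus $\gamma$ lies within $O(X^{-97/100}/u)$ of a fraction whose denominator divides $du_0$. This fraction satisfies~\eqref{eq:unique}, so it is $A/B$. Then
\[
B\leq d\gcd(u_0,B)\leq d\gcd(u,B)\ll X^{23/100}.
\]
Hence~\eqref{eq:resonant} holds, which contradicts nonresonance.
\end{proof}

\subsection{Aligned residues}

\begin{lemma}\label{lem:large}
For $K$ as in Lemma~\ref{lem:small}, the pairs with $\Delta\geq\Lambda^{-K}$ contribute $O(M^2)$.
\end{lemma}

\begin{proof}
Put $X=\max\set{\Lambda,\Delta}$ and $C=2(K+12)/\delta_0$, and let $y,z$ be as in Lemma~\ref{lem:overlap}(iii). By Lemma~\ref{lem:overlap}(ii), a set of pairs with a given $\Delta$ contributes at most $O(X^{K+4})$ times its weight.

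By~\eqref{eq:thincount}, for each $\Delta$ the types with $\min\set{\Delta_1,\Delta_2}<X^{-C}$ have total weight $O(X^{-K-6})$. Summed over $\Delta$, they contribute $O(1)$. So assume $\Delta_1,\Delta_2\geq X^{-C}$. This leaves $O((\ln X)^2)$ types for each value of $X$.

Suppose a set $\calE$ of pairs of one type is given, and apply Proposition~\ref{prop:structure} with $\delta=\delta_0$. By~\eqref{eq:thincount}, we have $\wt(\calE)\ll X^{-K-6}$ provided that
\begin{equation}\label{eq:goal}
u_0v_0>X^C\qquad\text{or}\qquad\calF\text{ is }O(X^{-C})\text{-thin.}
\end{equation}
Such sets, one for each type, contribute $O(1)$ in total. We use this in Steps~1 and~3.

\subsubsection*{Step 1: pairs that fail~\eqref{eq:regular}}
We verify~\eqref{eq:goal}. If $u_0v_0\leq X^C$, then the primes dividing $u_0v_0$ contribute at most $\omega(u_0v_0)/y\leq15C/\eta$ to the sum in~\eqref{eq:regular}. So for each pair in $\calF$, one of the variables $w\in\set{u_1,v_1,u_2,v_2}$ satisfies $\sum_{p\mid w,\,p>y}1/p\geq10C/\eta$. For every $W\geq1$,
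\[
\sum_{w<2W}\exp\parens*{y\sum_{p\mid w,\ p>y}\frac1p}\leq2W\prod_{p>y}\parens*{1+\frac{e^{y/p}-1}{p}}\ll W.
\]
Hence the proportion of such $w\sim W$ is $O(e^{-10Cy/\eta})=O(X^{-C})$, and~\eqref{eq:goal} holds.

\subsubsection*{Step 2: the main term}
For all other pairs Lemma~\ref{lem:overlap}(iii) applies, and $G\leq\theta^{-\kappa}\ll\Lambda^2$. If $\Delta\geq\Lambda^3$, it gives $\int_0^1f_qf_r\ll\psi(q)\psi(r)$, so these pairs contribute $O(M^2)$. From now on $\Delta<\Lambda^3$, so that $X\leq\Lambda^3$ and
\begin{equation}\label{eq:medium}
\int_0^1f_qf_r\ll\psi(q)\psi(r)+\Lambda^{\eta/2}G\,\frac{\psi(q)\psi(r)}{D}.
\end{equation}
The first term sums to at most $M^2$.

Consider the pairs with $u\leq z$. They fall into $O((\ln\Lambda)^4)$ types and dyadic ranges. Proposition~\ref{prop:ratios}, with $\xi=1$ and $Y=\Lambda^{O(1)}$, shows that $\sum\psi(q)\psi(r)/D\ll\Lambda^{\eta/2}M$ over these pairs. By~\eqref{eq:mass}, the second term of~\eqref{eq:medium} sums to $O(\Lambda^\eta\theta^{-\kappa}M)=O(M^2)$.

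Call a pair \emph{aligned} if for some $j\in J$
\begin{equation}\label{eq:aligned}
\sum_{\substack{p\in\calC,\ p>z\\c_p(j)=\kappa}}\frac1p>1.
\end{equation}
A pair that is not aligned has $G\ll\prod_{p\mid q}(1+(\kappa-1)/p)\leq\theta^{1-\kappa}$. By~\eqref{eq:sharpcount} with $\delta$ small in terms of $\eta$ and $K$, the pairs under consideration satisfy
\[
\sum\frac{\psi(q)\psi(r)}{D}\ll(\ln\Lambda)^2\,\theta^{-1}M\Lambda^{(6+2K)\delta}\ll\theta^{-1}\Lambda^{\eta/2}M.
\]
So for the pairs that are not aligned, the second term of~\eqref{eq:medium} again sums to $O(\Lambda^\eta\theta^{-\kappa}M)=O(M^2)$.

\subsubsection*{Step 3: aligned pairs with $u>z$}
We verify~\eqref{eq:goal}, assuming $u_0v_0\leq X^C$. Take a box that meets $\calF$, and put $U=u_0U_2V_1$. Then $u\asymp U$ in this box, $U\gg z=X^{4C}$, and $U_2V_1\gg U^{3/4}$. Fix $u_1$ and $v_2$, and hence $v$. We must show that the proportion of $(u_2,v_1)$ giving pairs in $\calF$ is $O(X^{-C})$. Let $w\sim W$ be whichever of $u_2,v_1$ has the longer range, and write $u=u'w$. Then
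\[
W\gg U^{3/8}\gg X^{3C/2}.
\]

Suppose $\kappa=2$, and fix $u'$ as well. The value $\psi(r)$ is determined by $v$ and the type, and there are at most two possibilities for $\psi(q)$. Fix one. This fixes $A_q,B_q,A_r,B_r$, which are all $O(U)$ by~\eqref{eq:dirichlet}, since $\psi(q),\psi(r)\geq X^{-C}/u$.

If $c_p(j)=2$, then $\Omega_q(p)$ and $\Omega_r(p)$ have two elements each, so $p\nmid A_qB_qA_rB_r$. Subtracting the two congruences counted by $c_p(j)$ shows that $p$ divides
\[
n(w)=(u'wA_qB_r)^2-(vA_rB_q)^2.
\]
In particular, alignment requires $A_q\neq0$, and then $n(w)=0$ for at most one $w\sim W$. For the other $w$ we have $0<\abs{n(w)}\ll U^6$. So $n(w)$ has $O(1)$ prime factors exceeding $W$, and they contribute $O(1/z)$ to~\eqref{eq:aligned}. For these $w$, alignment therefore implies
\[
\sum_{\substack{z<p\leq W\\p\mid n(w),\ p\nmid u'A_qB_r}}\frac1p>\frac12.
\]
Each prime in this sum confines $w$ to two residue classes, so the mean of the sum over $w\sim W$ is $O(\sum_{p>z}p^{-2})=O(1/z)$. The proportion of aligned pairs is thus $O(1/W+1/z)=O(X^{-C})$.

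Suppose $\kappa=1$. Then $c_p(j)=1$ exactly when $p\mid j$. If $0\in J$, then $\abs{u-v}\ll X$ because $\gamma\neq0$. For fixed $u'$, this holds for a proportion $O(X/W)=O(X^{-C})$ of the $w$. Otherwise the integer $j$ in~\eqref{eq:aligned} satisfies $0<\abs{j}\ll U$. It has $O(1)$ prime factors exceeding $Z:=U^{1/(2\tau+3)}$, and they contribute $O(1/z)$ to~\eqref{eq:aligned}. If $p\mid j$, then the definition of $J$ gives
\begin{equation}\label{eq:modp}
\norm*{\frac{u_0\gamma}{p}\,u_2v_1-\frac{v\gamma}{p}}\leq\frac{4X}{p}.
\end{equation}
So the sum of $1/p$ over the primes $z<p\leq Z$ satisfying~\eqref{eq:modp} exceeds $1/2$.

We claim that for each prime $z<p\leq Z$, the proportion of $(u_2,v_1)$ satisfying~\eqref{eq:modp} is less than $p^{-1/4}$. If not, Lemma~\ref{lem:bilinear} applies with $\xi=p^{-1/4}$ and $\rho=4X/p$. It gives $d\ll p^{3/4}$ such that
\[
\norm{du_0\gamma}\leq p\norm*{\frac{du_0\gamma}{p}}\ll\frac{Xu_0p^{3/4}}{U}\leq\frac{p^2}{U},
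\]
where we used $Xu_0\leq z<p$. But $du_0\ll p^2$, so $\norm{du_0\gamma}\gg p^{-2\tau}$. Then $p^{2\tau+3}\leq U\ll p^{2\tau+2}$, which is impossible since $p>\Lambda_0$. This proves the claim.

The mean of the above sum over $(u_2,v_1)$ is therefore at most $\sum_{p>z}p^{-5/4}\ll z^{-1/4}=X^{-C}$. Markov's inequality gives~\eqref{eq:goal}, and the lemma is proved.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:all} and~\ref{thm:dio}}

\begin{proof}
We are given $\psi$ with
\begin{equation}\label{eq:given}
\sum_{q}\parens*{\frac{\varphi(q)}{q}}^\kappa\frac{\psi(q)}{\lambda(q)^\eps}=\infty.
\end{equation}
Choose $0<\eta<\min\set{\eps,1/10}$, and let $i\in\NN$. We construct a block with $\min\calQ\geq i$ whose function is at most $\psi$.

Assign each $q\geq i$ to the class $(\Lambda,\theta)$, where $\Lambda$ is the least power of two with $\Lambda\geq\max\set{\Lambda_0,\lambda(q)}$, and $\theta$ is the power of two with $\varphi(q)/q\sim\theta$. By~\eqref{eq:lambda} we have $1/\theta\ll\Lambda$, so there are $O(\ln\Lambda)$ classes for each $\Lambda$. Put $M_0=\theta^{-\kappa}\Lambda^\eta$. If $\sum\psi(q)\leq2M_0$ on every class, then the tail of~\eqref{eq:given} would be $O(\Lambda_0^\eps\sum_\Lambda\Lambda^{\eta-\eps}\ln\Lambda)$, which is finite. So some class has $\sum\psi(q)>2M_0$. On this class, replace each positive $\psi(q)$ by the largest power of two not exceeding $\min\set{\psi(q),M_0}$. We can then select a finite subset $\calQ$ on which the new values have sum $M\asymp M_0$. This is the required block.

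Let $F_i=(2M)^{-1}\sum_{q\in\calQ}f_q$. It has integral $1$ and vanishes outside $\bigcup_{q\geq i}E_q(\psi,\gamma)$. The sequence $(F_i)$ is bounded in $L^2$ by Proposition~\ref{prop:qia}, and $\widehat{F_i}(n)\to0$ for $n\neq0$ by Lemma~\ref{lem:equi}. Lemma~\ref{lem:full} gives $\meas(W'(\psi,\gamma))=1$.
\end{proof}

\section{Counterexamples}

In this section we prove Theorem~\ref{thm:sharp}. As in~\cite{HMP,HL}, the denominators are divisors $N/k$ of a product $N$ of primes, and the saving comes from a sieve that removes two classes modulo each prime. We obtain the optimal saving by using only those $k$ with a prescribed, abnormally large number of prime factors.

\begin{lemma}\label{lem:example}
Let $\gamma=A/B$ be a nonzero rational, with $B\geq1$. For large $z$, put $L=\ln z$ and $N=\prod_{L^4<p\leq z}p$. There is a function $\psi_z$, supported on divisors of $N$, such that as $z\to\infty$,
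\[
\meas\parens*{\bigcup_qE_q(\psi_z,\gamma)}\to0\qquad\text{and}\qquad\sum_q\psi_z(q)=L^{2+o(1)},
\]
and on its support $\log\log q\asymp L$ and $\varphi(q)/q=L^{-1+o(1)}$.
\end{lemma}

\begin{proof}
Take $z$ so large that $L^4>\abs{A}B$. Put $\theta=\varphi(N)/N\asymp(\ln L)/L$ and $T=\lceil L^2\rceil$. Let $e_t$ be the sum of $1/k$ over the divisors $k$ of $N$ with $\omega(k)=t$. Define
\[
\psi_z(N/k)=\frac{\rho}{k}\quad\text{for }k\mid N\text{ with }\omega(k)=T,\qquad\text{where}\quad\rho=\frac{1}{e_T\theta^2\ln L},
\]
and $\psi_z=0$ elsewhere. Then $\sum\psi_z(q)=\theta^{-2}/\ln L=L^{2+o(1)}$. For these $k$ we have $\sum_{p\mid k}1/p\leq T/L^4\ll1$ and $k\leq z^T$. So $q=N/k$ satisfies $\varphi(q)/q\asymp\theta$ and $\ln q\asymp z$.

Modulo $1$, the set $E_{N/k}(\psi_z,\gamma)$ consists of intervals of radius $\rho/N$ centered at the points $n/(BN)$, where
\[
n=k(aB+A),\qquad\gcd(a,N/k)=1.
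\]
We bound the proportion of residues modulo $N$ that are represented by such $n$. Those divisible by more than $T$ of the primes of $N$ have proportion at most
\[
e_{T+1}\leq\frac{e_T}{T+1}\sum_{p\mid N}\frac1p\ll\frac{e_T\ln L}{L^2}\ll e_T\theta^2.
\]
The others have $\gcd(n,N)=k$. For each $p\mid N/k$, such an $n$ avoids the two distinct classes $0$ and $kA$ modulo $p$. Their proportion is therefore at most
\[
\sum_{k\mid N,\ \omega(k)=T}\frac1k\prod_{p\mid N/k}\parens*{1-\frac2p}\ll e_T\theta^2.
\]
So there are $O(BNe_T\theta^2)$ centers modulo $1$, and the union has measure $O(B/\ln L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For every $0<\eps<2$, the function $\psi_z$ contributes $L^{\eps+o(1)}$ to each of the two series in the theorem.

For each nonzero rational $\gamma_0$ and each $i\in\NN$, choose $z\geq i$ so large that the union in Lemma~\ref{lem:example} has measure less than $2^{-i}$. With $\psi_z$ fixed, the measure of $\bigcup_qE_q(\psi_z,\gamma)$ is continuous in $\gamma$, so the same bound holds on an open interval around $\gamma_0$. Let $\calG_i$ be the union of these intervals over $\gamma_0$, and let $\calG=\bigcap_i\calG_i$. This set is residual and contains the nonzero rationals. For $\gamma\in\calG$, choose for each $i$ one of the functions $\psi_z$ whose union at $\gamma$ has measure less than $2^{-i}$. Pass to a subsequence with disjoint supports, and let $\psi$ be its sum. Both series diverge, and $\meas(W'(\psi,\gamma))=0$ by the Borel--Cantelli lemma. This proves~(a), and also~(b) for rational $\gamma$.

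Now let $\gamma$ be irrational. We transfer the example for the shift $1$ to the shift $\gamma$ by means of primes in a Bohr set; for earlier uses of Bohr sets in such constructions, see~\cite{Ramirez,HR}. Take $\psi_z$ and $N$ from Lemma~\ref{lem:example} with $A=B=1$, and let $\rho_0$ be the least positive value of $\psi_z$. By Vinogradov's theorem~\cite{Vinogradov}, the multiples of an irrational number by the primes are equidistributed modulo $1$. Hence the primes $\ell$ for which
\[
\abs{\ell\gamma-1-n_\ell N}<\rho_0/2\qquad\text{for some }n_\ell\in\ZZ
\]
have positive relative density, and the sum of their reciprocals diverges. Choose finitely many such primes $\ell>z$ with $1\leq\sum1/\ell\leq2$, and let $R$ be their product. Define
\[
\tilde\psi_z(qR/\ell)=\frac{\psi_z(q)}{2\ell}\qquad(q\mid N,\ \ell\mid R\text{ prime}),
\]
and $\tilde\psi_z=0$ elsewhere. The integers $qR/\ell$ are distinct and $\varphi(R)/R\asymp1$. So $\tilde\psi_z$ also contributes $L^{\eps+o(1)}$ to the series in~(b).

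Suppose that $\abs{(qR/\ell)\alpha-a-\gamma}<\psi_z(q)/(2\ell)$ with $\gcd(a,qR/\ell)=1$. Multiplying by $\ell$ gives
\[
\abs{q(R\alpha)-(\ell a+n_\ell N)-1}<\psi_z(q),
\]
and $\gcd(\ell a+n_\ell N,q)=1$ because $q\mid N$ and $\ell\nmid N$. Thus $R\alpha\in E_q(\psi_z,1)$ modulo $1$. Since $\alpha\mapsto R\alpha$ preserves Lebesgue measure modulo $1$,
\[
\meas\parens*{\bigcup_qE_q(\tilde\psi_z,\gamma)}\leq\meas\parens*{\bigcup_qE_q(\psi_z,1)}\to0.
\]
Summing the functions $\tilde\psi_z$ over a rapidly increasing sequence of $z$ proves~(b).
\end{proof}

\end{document}
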